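\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\one{\mathbf 1}\def\N{\mathrm N}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\fq{\mathfrak q}\def\fa{\mathfrak a}\def\fl{\mathfrak l}
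\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}

\title[Twists by Values of Quadratic Polynomials]{Ranks of Elliptic Curves Twisted by Integer Values of Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with no rational point of order $2$, and let $Q$ be an irreducible quadratic polynomial. We show that, unless root numbers forbid it, the twist $E^{Q(n)}$ has rank $0$ for at least $X/(\log X)^{2/5}$ integers $n\le X$, once $X$ is large. The same holds for $2$-Selmer rank $1$. This applies to the fibres of $(1+t^2)y^2=f(x)$ above the integers, where the twisting parameters are as sparse as the squares. The proof combines $2$-descent with a two-point correlation estimate on $\SL_2(\Z)$, and needs no information about prime values of $Q$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

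For an elliptic curve $E:y^2=f(x)$ over $\Q$, write $E^d$ for the twist $dy^2=f(x)$. Goldfeld \cite{Go} conjectured that almost every $E^d$ has rank $0$ or $1$, according to its root number. The existence of infinitely many twists of each of these ranks follows from the theorems of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Ko}, together with nonvanishing results such as \cite{BFH,MM}. Smith \cite{Sm} has now shown that almost every twist has $2^\infty$-Selmer corank at most $1$, and the analytic form of the conjecture is the subject of the recent preprint \cite{OAI}.

Such theorems give no information about a prescribed set of twists of density zero, for example the fibres of an elliptic surface $Q(t)y^2=f(x)$ with $\deg Q=2$. Munshi \cite{Mu1,Mu2} approached these surfaces through moments of $L$-functions, with $Q(t)=1+t^2$ as the model case, and obtained fibres of rank $1$ when $E$ has complex multiplication. Hamdar and Sabuncu \cite{HS} treated curves without complex multiplication, and found infinitely many $d=a^2+b^2$ with $E^d$ of rank $1$. See also Huang--Wei \cite{HW} and Wei--Zhai \cite{WZ}. In all these works $t=a/b$ is rational, so the set of twists is thin only by a power of a logarithm.

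Here we take $t$ to be an integer. There are only about $T^{1/2}$ numbers $n^2+1$ up to $T$, and both of the usual methods meet an obstacle. A first moment would involve $X$ values of $L$-functions of conductor about $X^4$, and we know of no way to evaluate it. A descent requires control of all the prime factors of $n^2+1$, including those larger than $n$, which one would normally get by assuming Schinzel's hypothesis. We carry out the descent unconditionally.

Let $N_E$ be the conductor of $E$, let $w(E)$ be its root number, and let $\Sel_2(E)$ be its $2$-Selmer group, so that
\[0\to E(\Q)/2E(\Q)\to\Sel_2(E)\to\Sha(E)[2]\to0\]
is exact. If $E(\Q)[2]=0$, then Monsky's theorem \cite{Mo} gives
\begin{equation}\label{parity}
(-1)^{\dim\Sel_2(E^d)}=w(E^d).
\end{equation}
Our main result says that this is the only obstruction to a minimal Selmer group.

\begin{theorem}\label{Main}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$, let $Q\in\Z[t]$ be a quadratic polynomial which is irreducible over $\Q$, and let $r\in\{0,1\}$. Suppose that $w(E^{Q(n)})=(-1)^r$ for infinitely many integers $n$. Then, for every $A>\log4-1=0.386\ldots$ and all large $X$,
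\[\#\{1\le n\le X:\ \dim_{\F_2}\Sel_2(E^{Q(n)})=r\}\ \ge\ \frac{X}{(\log X)^A}.\]
\end{theorem}

By the theory of Pell's equation, a square class contains $O(\log X)$ of the values $Q(n)$ with $n\le X$. The theorem therefore produces $X^{1-o(1)}$ distinct twists. For the fibration considered in \cite{Mu1,HS} it reads as follows.

\begin{corollary}\label{CorFib}
Let $E:y^2=f(x)$ with $f$ an irreducible cubic. Suppose that $w(E)=1$, or that the odd part of $N_E$ is not a square. For large $X$, there are at least $X/(\log X)^{2/5}$ positive integers $n\le X$ such that $(1+n^2)y^2=f(x)$ has rank $0$ and $\Sha[2]=0$.
\end{corollary}

For instance, one may take $f(x)=x^3+x+1$. The $2$-converse theorem of \cite{OAI} states that if an elliptic curve over $\Q$ has $2^\infty$-Selmer corank $0$ or $1$, then its analytic and algebraic ranks are equal to that corank. As \cite{OAI} is a preprint, we record its consequence separately. Nothing else in the paper depends on it.

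\begin{corollary}\label{CorAn}
Grant the $2$-converse theorem. Under the hypotheses of Theorem \ref{Main}, the curve $E^{Q(n)}$ has analytic and algebraic rank exactly $r$ for at least $X/(\log X)^{2/5}$ positive integers $n\le X$, once $X$ is large.
\end{corollary}

\begin{remark}
One expects a positive proportion in Theorem \ref{Main}, and we do not prove this. The logarithm is lost only at the last step: we find $\gg X$ suitable pairs $(n,m)$ with $m\mid Q(n)$ and $m\asymp n\asymp X$, but one $n$ may occur in many pairs. Curves with a rational point of order $2$ are not covered, because we need primes at which $E[2]$ has no local cohomology.
\end{remark}

Among other results on polynomial twists, Koymans--Pagano--Sofos \cite{KPS} bound the average rank when $E[2]\subset E(\Q)$, and Bortolussi \cite{Bo} studies Selmer ranks on average over the polynomial. Koymans--Pagano \cite{KP} control twists by products of linear forms in two variables, using prime values of those forms. We are not aware of an earlier bound of size $X^{1-o(1)}$, in either rank, for a general curve and a fixed irreducible quadratic polynomial.

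\subsection{Strategy of the Proof}
Take $Q(t)=t^2+1$. If $x,y\in\Z[i]$ satisfy $\det(x,y)=1$, then $\bar xy=n+i$ and
\[n^2+1=\N x\cdot\N y.\]
Call a good odd prime $\ell$ \emph{silent} if $E(\Q_\ell)[2]=0$. Such a prime imposes no condition on the Selmer group of any twist. Let $h(x)$ indicate that $\N x$ is a large silent prime times a small cofactor. When $h(x)=h(y)=1$, the Selmer group of $E^{n^2+1}$ is determined by small primes.

We first show that $h(x)$ and $h(y)$ are independent, on a logarithmic average and in every congruence class (Proposition \ref{TwoPoint}). Multiplying $x$ and $y$ by a small Gaussian prime of norm $p$ preserves $h$ and changes the determinant to $p$. After averaging over $p$, we can drop the condition that $x$ be divisible by this prime. What remains is a bilinear form in a prime determinant, and this is controlled by the distribution of $h$ in almost all sectors of bounded area.

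It could still happen that the Selmer group is large whenever $h(x)=h(y)=1$, and a sieve cannot exclude this. We therefore place our pairs in a complete bipartite graph, with vertices $x_i,y_j$, in which \emph{every} product $\N x_i\cdot\N y_j$ is a square times a value of $Q$. The large primes belong to the vertices. On the other hand, each edge has its own Legendre symbols at the small primes, and a positive proportion of the values of these symbols give Selmer rank at most $1$ (Proposition \ref{Random}). A count of $4$-cycles then shows that no large set of vertices can avoid the good edges.

\begin{remark}
The plan of Proposition \ref{TwoPoint} is that of Tao's theorem on two-point correlations \cite{Ta}, which Ter\"av\"ainen \cite{Ter} adapted to the large prime factors of $n$ and $n+1$. Lemma \ref{Sparse} is a version of Tao's entropy decrement argument, written with exponential moments. Lemma \ref{Short} follows the method of Matom\"aki and Radziwi\l\l{} \cite{MR}, which was brought to Gaussian sectors by J\"arviniemi and Ter\"av\"ainen \cite{JT}. The dispersion in Lemma \ref{Det} is modelled on Fouvry--Iwaniec \cite{FI}. The bipartite graph is an analogue of the special sets of Heath-Brown \cite{HB} and Hildebrand \cite{Hi}. Silent primes and the prime-by-prime study of Selmer ranks come from \cite{MaR,KMR}.
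\end{remark}

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, and $p,\ell$ always denote primes. A star on a sum restricts it to primitive vectors. The symbols $\bP$ and $\bE$ denote probability and expectation. Throughout, $Q(t)=at^2+bt+Q(0)$ has discriminant $D$. Implied constants may depend on $E$, on $Q$ and on data declared to be fixed, unless they are called absolute.

\section{Preliminaries}

\subsection{Lattice Points}
Let $k=\Q(\sqrt D)$, and identify $\cO=\Z[\sqrt D]$ with $\Z^2$ using the basis $1,\sqrt D$. Define $B$ by $\bar xy=B(x,y)+\det(x,y)\sqrt D$, so that
\begin{equation}\label{norm}
\N x\cdot\N y=B(x,y)^2-D\det(x,y)^2.
\end{equation}
Let $G$ be the identity component of $(k\otimes\R)^\times$, and put $\cO^+=\cO\cap G$. For $x\in G$ set $|x|=\sqrt{\N x}$. Let $\theta(x)$ be $\arg x$ if $D<0$, and $\frac12\log(x/\bar x)$ if $D>0$.

A \emph{sector} is a set $\cA=\{x\in G:|x|\in I,\ \theta(x)\in T\}$, where $I\subset(0,\infty)$ and $T$ are compact intervals and $|T|\le1$. We write $\cA_R$ for the set of primitive points of $\cO$ in $R\cA$. When working in one sector, we change basis by an element of $\SL_2(\Z)$ so that the first coordinate satisfies $x_1\asymp R$ on $\cA_R$.

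\begin{lemma}\label{Geom}
Fix a sector $\cA$. A sublattice of index $m$ contains $O(1+H/m)$ points $x\in\cA_R$ with $\theta(x)$ in a given interval of length $H/R^2$. Given $x\in\cA_R$ and $n\in\Z$, there are $O(1)$ points $y\in\cA_R$ with $\det(x,y)=n$, and they satisfy $\theta(y)-\theta(x)\ll|n|/R^2$.
\end{lemma}
\begin{proof}
Order the points by angle. Consecutive ones span, with the origin, non-overlapping triangles of area at least $m/2$ inside a region of area $O(H)$. For the second claim, note that $y$ is determined modulo $\Z x$, and that $y_2/y_1-x_2/x_1=n/(x_1y_1)$.
\end{proof}

A \emph{unimodular pair} is a pair $x,y\in\cO^+$ with $\det(x,y)=1$ and $B(x,y)>0$. We view it as the matrix in $\SL_2(\Z)$ with columns $x,y$.

\begin{lemma}\label{Count}
Fix a compact convex set $\cD\subset(0,\infty)^2$ and a bounded interval $T$, of length at most $2\pi$ if $D<0$. For $g\in\SL_2(\Z/m\Z)$, the number of unimodular pairs $(x,y)\equiv g\pmod m$ with $(|x|,|y|)\in R\cD$ and $\theta(x)\in T$ is
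\[c_D\frac{|T|\operatorname{vol}(\cD)}{|\SL_2(\Z/m\Z)|}R^2+O(m^CR^{2-\kappa}),\]
where $c_D>0$, and $C,\kappa>0$ are absolute.
\end{lemma}
\begin{proof}
This is the classical equidistribution of $\SL_2(\Z)$ in residue classes, and we recall the argument. Cut $T$ into short pieces and use the coordinates $(x_1,y_1,x_2/x_1)$. The coprime rows $(x_1,y_1)$ in a primitive class modulo $m$ are counted by M\"obius inversion, with a density independent of the class. Each row determines $x_2$ modulo $mx_1$. Write $m=m_1m_2$, with $m_1$ the largest divisor of $m$ coprime to $y_1$. Then $(m_2,m_1x_1)=1$, the class of $x_2$ modulo $m_2$ is fixed, and $x_2y_1\equiv g_{22}x_1-1\pmod{m_1x_1}$. For fixed $x_1$ and $n\ne0$, the sum of $e(nx_2/(mx_1))$ over $y_1$ in an interval is thus an incomplete Kloosterman sum. It is $\ll(|n|m)^{O(1)}R^{2/3}$ by Weil's bound, and the Erd\H os--Tur\'an inequality concludes the proof.
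\end{proof}

Let $M$ be a positive multiple of $2D$. If $D<0$, put $U=\{1\}$ and $\Theta=2\pi$. If $D>0$, let $U$ be generated by a unit $u\in\cO^+$ with $u\equiv1\pmod M$ and $\Theta:=\theta(u)>0$. Put $\chi_j(x)=e(j\theta(x)/\Theta)$. The primitive $x\in\cO^+/U$ with $\N x\le N$ have angles spaced by $\gg1/N$ modulo $\Theta$. The large sieve therefore gives
\begin{equation}\label{mvt}
\sum_{|j|\le J}\Big|\sideset{}{^*}\sum_{x\in\cO^+/U,\ \N x\le N}a_x\chi_j(x)\Big|^2\ll(J+N)\sum|a_x|^2.
\end{equation}

Let $\cP_M$ be the set of primes $p=\N\pi_p$ with $\pi_p\in\cO^+$ and $\pi_p\equiv1\pmod M$. We fix one $\pi_p$ for each $p$. These are the primes $p\nmid M$ which split completely in a certain class field of $k$, Galois over $\Q$. By the Siegel--Walfisz theorem in that field \cite{Mi}, there are $\rho>0$ and a finite set $\cX$ of primitive Dirichlet characters such that, for every $C$,
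\begin{equation}\label{SW}
\sum_{p\le t,\ p\in\cP_M}\chi(p)\log p=\rho t\,\one_{\chi\in\cX}+O_C\big(t(\log t)^{-C}\big)
\end{equation}
for all primitive $\chi$ of conductor at most $(\log t)^C$.

\subsection{Selmer Groups}\label{sec-sel}
Let $z_0\ge10$ exceed every prime factor of $DN_E$, and let $\Sigma$ consist of $\infty$ and the primes up to $z_0$. Fix a square class in $\Q_v^\times$ for each $v\in\Sigma$. Let $\cS$ be a finite set of primes outside $\Sigma$, and let $\sigma\in\{\pm1\}^{\cS}$. To $\ell\in\cS$ attach the class of $\ell u$, where $(\frac u\ell)=\sigma(\ell)$. Define
\[\Sel(\cS,\sigma)\subset H^1(\Q,E[2])\]
by imposing, at each place of $\Sigma\cup\cS$, the Kummer condition of the twist of $E$ by the attached class, and the unramified condition elsewhere.

The \emph{width} of $\ell\notin\Sigma$ is $t=\dim E(\Q_\ell)[2]$, and $H^1(\Q_\ell,E[2])$ has dimension $2t$. Silent primes are those of width $0$. Thus $\Sel(\cS,\sigma)=\Sel_2(E^d)$ whenever $d$ lies in the given classes at $\Sigma\cup\cS$ and every other prime dividing $d$ to an odd power is silent.

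\begin{lemma}\label{Step}
Let $\ell\notin\Sigma\cup\cS$, and let $\nu$ be the dimension of the image of $\Sel(\cS,\sigma)$ in $H^1(\Q_\ell,E[2])$. Adjoin $\ell$ to $\cS$.
\begin{enumerate}
\item If $\ell$ has width $1$, the dimension changes by $1-2\nu$.
\item If $\ell$ has width $2$, it changes by $-2$ when $\nu=2$, and by $0$ when $\nu=1$. When $\nu=0$, it changes by $0$ for one value of $\sigma(\ell)$ and by $2$ for the other.
\end{enumerate}
\end{lemma}
\begin{proof}
See \cite[\S\S5--7]{KMR}. In brief, $H^1(\Q_\ell,E[2])$ is a quadratic space, and the Selmer group relaxed at $\ell$ has Lagrangian image. In width $1$ the only Lagrangians are the unramified one and the ramified one. In width $2$ there are two families of three pairwise transverse Lagrangians, and members of different families meet in a line. One family consists of the unramified condition and the two ramified ones.
\end{proof}

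\subsection{Divisors}
Let $\Delta(n)=\max_u\#\{m\mid n:e^u<m\le e^{u+1}\}$ be the Erd\H os--Hooley function.

\begin{lemma}\label{Ten}
For fixed real $t\ge1$ we have $\sum_{n\le X}\Delta(|Q(n)|)^t\le X(\log X)^{2^t-t-1+o(1)}$.
\end{lemma}
\begin{proof}
This is a theorem of Tenenbaum \cite{Te}, valid for every irreducible polynomial; see also \cite{NT}. The content of $Q$ only affects the sum by a bounded factor.
\end{proof}

\section{A Two-Point Correlation for Unimodular Pairs}

Fix $0<\epsilon<1/10$ and a modulus $M$ as above. For each large $Y$, let $\cQ$ be a set of ideals of $\cO$ whose norms are primes in $(Y^{1-2\epsilon},Y^{1-\epsilon}]$. Put
\[h(x)=\#\{\fq\in\cQ:x\in\fq\},\qquad\delta=\sum_{\fq\in\cQ}\frac1{\N\fq}.\]
Then $0\le\delta\le1$, and $h(x)\in\{0,1\}$ for $0<\N x\ll Y$. Moreover $h(\mu x)=h(x)$ whenever $\mu\in\cO^+$ and $\N\mu\le\sqrt Y$. All estimates in this section are uniform for $\sqrt Y/\log Y\le R\le\sqrt Y$.

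\begin{proposition}\label{TwoPoint}
Fix $g\in\SL_2(\Z/M\Z)$ and a compact convex set $\cD\subset(0,\infty)^2$. Let
\[S(R)=\frac1{R^2}\sum\big(h(x)h(y)-\delta^2\big),\]
where the sum is over unimodular pairs $(x,y)\equiv g\pmod M$, taken modulo $U$, with $(|x|,|y|)\in R\cD$. Then
\[\lim_{\omega\to\infty}\limsup_{Y\to\infty}\frac1{\log\omega}\bigg|\int_{\sqrt Y/\omega}^{\sqrt Y}S(R)\frac{dR}R\bigg|=0.\]
\end{proposition}

\subsection{Narrow Sectors}
Fix $x_0\in\cO$ and a compact interval $I\subset(0,\infty)$, and set
\[F(j;R)=\frac1{R^2}\sideset{}{^*}\sum_{\substack{x\in\cO^+/U,\ |x|\in RI\\x\equiv x_0\ (M)}}(h(x)-\delta)\chi_j(x).\]

\begin{lemma}\label{Point}
There is $c=c(\epsilon)\in(0,1/4)$ such that $F(j;R)\ll Y^{-2c}$ for $|j|\le R^2$.
\end{lemma}
\begin{proof}
Remove primitivity by M\"obius inversion. Common factors $m>Y^{\epsilon/10}$ contribute $O(Y^{-\epsilon/10})$. For smaller $m$ we open the definitions of $h$ and $\delta$. It is then enough to show, for $\fa=\cO$ and for $\fa\in\cQ$, and for any class $x_0'$, that
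\[\sum_{\substack{x\in(\fa\cap G)/U,\ m|x|\in RI\\x\equiv x_0'\ (M)}}\chi_j(x)=\frac{R^2}{m^2\N\fa}\big(c_1\one_{j=0}+O(Y^{-2c})\big),\]
with $c_1$ independent of $\fa$. Write $\fa=\mu\fa_0$, with $\mu\in k\cap G$ and $\fa_0$ in a fixed finite set of ideals. After dividing by $\mu$, we are summing over the points of a coset of $M\fa_0$ with $|x|\in VI$ and $0\le\theta(x)<\Theta$, where $V=R/(m|\mu|)\ge Y^{\epsilon/3}$. If $|j|\le V^{1/2}$, comparison with the integral gives the main term with an error $O(V^{3/2})$.

Otherwise choose an integer $2\le\nu\ll1/\epsilon$ with $V^{-3/2}<|j|V^{-\nu}\le V^{-1/2}$. The $\nu$-th derivative of $\theta$ in the direction of $1\in\cO$ is $\pm(\nu-1)!\,|x|^{-\nu}$ times $\sin\nu\theta$ or $\sinh\nu\theta$. Discard the $O(V^{19/10})$ points at which the last factor is less than $V^{-1/10}$ in size. The remaining points form $O(V)$ progressions of length $O(V)$ in that direction. On each of them the $\nu$-th derivative of the phase is, in size, $\gg|j|V^{-\nu-1/10}$ and $\ll|j|V^{-\nu}$. Van der Corput's estimate \cite[Theorem 5.13]{Ti} now saves a power of $V$ depending only on $\nu$.
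\end{proof}

\begin{lemma}\label{Short}
Let
\[Z(\vartheta)=\frac1H\sideset{}{^*}\sum_{\substack{x\in\cO^+,\ |x|\in RI,\ x\equiv x_0\ (M)\\\vartheta\le\theta(x)\le\vartheta+H/R^2}}(h(x)-\delta).\]
Then $\lim_{H\to\infty}\limsup_{Y\to\infty}\int_0^\Theta|Z(\vartheta)|^2d\vartheta=0$.
\end{lemma}
\begin{proof}
Write $F(j)=F(j;R)$ and $J=R^2/\sqrt H$. By Parseval's identity and \eqref{mvt}, the integral is
\[\ll\sum_j|F(j)|^2\min\Big(1,\frac{R^2}{H|j|}\Big)^2\ll\sum_{|j|\le J}|F(j)|^2+\frac1H.\]
Let $i_0$ be a large integer, and let $H$ be large in terms of $i_0$. Put $L_i=\exp(4^i)$ for $i_0\le i\le i_1$, where $i_1$ is maximal with $L_{i_1}^4\le\log Y$. Thus $L_{i_1}>(\log Y)^{1/16}$. A prime $p\in\cP_M$ has \emph{level} $i$ if $L_i<\log p\le L_i^2$. The sum of $1/p$ over these primes is $\cL_i\asymp4^i$. Cut their range into $O(L_i^3)$ intervals $(P,P^+]$ with $P^+\le(1+4^{-i})P$, and put
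\[\Pi_P(j)=\frac1P\sum_{\substack{P<p\le P^+\\p\in\cP_M}}\chi_j(\pi_p),\qquad F_i(j)=\frac1{\cL_i}\sum_{P\text{ of level }i}\Pi_P(j)F(j;R/\sqrt P).\]

We first claim that
\begin{equation}\label{TK}
\sum_{|j|\le R^2}|F(j)-F_i(j)|^2\ll4^{-i}.
\end{equation}
Expand $F_i$ as a sum over $x=\pi_px'$, noting that $h(x)=h(x')$ and $x\equiv x'\pmod M$. Let $\omega_i(x)$ count the $p$ of level $i$ with $\pi_p\mid x$. Compared with $F$, a primitive $x$ receives the weight $\omega_i(x)/\cL_i$. The only exceptions have $|x|/R$ within $O(4^{-i})$ of an endpoint of $I$, and their weight is no larger. Since $p\le Y^{o(1)}$, counting lattice points gives the Tur\'an--Kubilius bound
\[\sum_{x\in\cO^+/U,\ |x|\ll R}(\omega_i(x)-\cL_i)^2\ll R^2\cL_i,\]
so the primitive terms are acceptable by \eqref{mvt}. An imprimitive $x$ equals $px''$ with $x''$ primitive and $|x''|\asymp R/p$, and then $\chi_j(x)=\chi_j(x'')$. Such an $x''$ arises from $O(p)$ primes, so the multiplicities have square sum $\ll\sum_pp\cdot R^2/p^2=R^2\cL_i$. Another use of \eqref{mvt} proves \eqref{TK}.

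Next, if $P_1^n\ge P$, we claim that
\begin{equation}\label{moment}
\sum_{|j|\le R^2}\big|\Pi_{P_1}(j)^nF(j;R/\sqrt P)\big|^2\ll4^nn!^2.
\end{equation}
Put $N=P_1^nR^2/P$. Let $\tau_1(x)$ count the divisors of $x$ which are products of elements $\pi_p$ with $P_1<p\le2P_1$. This function is submultiplicative and has bounded mean square. The product in \eqref{moment} is supported on $\N x\ll2^nN$, with coefficients at most $n!\,\tau_1(x)/N$. Write $x=mx''$ with $x''$ primitive, so that all prime factors of $m$ lie in $(P_1,2P_1]$. By \eqref{mvt}, the terms with a given $m$ have $\ell^2$-norm $\ll2^nn!\,\tau_1(m)/m$. As $\sum_m\tau_1(m)/m\ll1$, this proves \eqref{moment}. The same bound holds without the factor $F$ if $P_1^n\ge R^2$.

Put $c_i=c(1-1/i)$, with $c$ as in Lemma \ref{Point}. Let $\cT_i$ be the set of $|j|\le J$ for which $i$ is the least level such that $|\Pi_P(j)|\le P^{-c_i}$ for all $P$ of that level. Let $\cT_\infty$ be the set of the remaining $|j|\le J$. At level $i_0$ we have $J\le R^2/P$, so \eqref{mvt} gives
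\[\sum_{j\in\cT_{i_0}}|F_{i_0}(j)|^2\ll L_{i_0}^6\exp(-cL_{i_0})\ll4^{-i_0}.\]
If $i>i_0$ and $j\in\cT_i$, then $|\Pi_{P_1}(j)|>P_1^{-c_{i-1}}$ for some $P_1$ of level $i-1$. Applying \eqref{moment} with $n=\lceil\log P/\log P_1\rceil$, we get
\[\sum_{j\in\cT_i}|F_i(j)|^2\ll L_i^9\max_{P,P_1}P^{-2c_i}(PP_1)^{2c_{i-1}}4^nn!^2\ll L_i^9\exp(-cL_i/i^2)\ll4^{-i}.\]
Here we used $c_i-c_{i-1}\ge c/i^2$ and $P_14^nn!^2\le P^{O(4^i/L_{i-1})}$.

Finally, each $j\in\cT_\infty$ has $|\Pi_{P_1}(j)|>P_1^{-c}$ for some $P_1$ of level $i_1$. The moment bound with $n=\lceil2\log R/\log P_1\rceil\ll(\log Y)^{15/16}$ gives $|\cT_\infty|\le Y^{2c+o(1)}$. By Lemma \ref{Point}, these $j$ contribute $o(1)$ to $\sum|F(j)|^2$. Together with \eqref{TK}, this yields $\sum_{|j|\le J}|F(j)|^2\ll4^{-i_0}+o(1)$, and $i_0$ was arbitrary.
\end{proof}

\subsection{Prime Determinants}

\begin{lemma}\label{Det}
Fix sectors $\cA'\subset\cA$ and a class modulo $M$. Let $\beta$ equal $h-\delta$ on the points of $\cA'_R$ in this class, and $0$ elsewhere. Uniformly for $\alpha:\cA_R\to[-1,1]$, and for either sign,
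\[\sum_{\substack{P<p\le2P\\p\in\cP_M}}\frac1p\sum_{\det(x,y)=\pm p}\alpha(x)\beta(y)=o\Big(\frac{R^2}{\log P}\Big),\]
where we let $Y\to\infty$ first and $P\to\infty$ afterwards.
\end{lemma}
\begin{proof}
The two signs are treated alike, and we take $+$. Put $L=\log P$. Let $\nu(p)=(P/p)\log p$ on the primes in the sum, and $\nu=0$ elsewhere. By Lemma \ref{Geom} it suffices to show that $\sum\alpha(x)\beta(y)\nu(\det(x,y))=o(R^2P)$. Choose a smooth $\psi\ge0$, compactly supported in $(0,\infty)$, with $\psi(x_1/R)\ge1$ on $\cA_R$. By Cauchy--Schwarz we need
\begin{equation}\label{disp}
\sum_{y,y'}\beta(y)\beta(y')\cK(y,y')=o(R^2P^2),\quad\text{where}\quad\cK=\sum_{x\in\Z^2}\psi\Big(\frac{x_1}R\Big)\nu(\det(x,y))\nu(\det(x,y')).
\end{equation}
Write $q=\det(y,y')$, $p=\det(x,y)$ and $p'=\det(x,y')$. Then $qx=p'y-py'$, which forces $q\ll P$. The triple $(y,p,q)$ determines $(x,y')$ up to $O(1)$ choices, so the terms with $|q|\le P/L^{10}$ contribute $O(R^2P^2/L^8)$.

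For the other terms, define the unit $\lambda$ modulo $q$ by $y'\equiv\lambda y\pmod q$. Then
\[\cK(y,y')=\sum_{p'\equiv\lambda p\ (q)}\nu(p)\nu(p')\psi\Big(\frac{p'y_1-py_1'}{qR}\Big).\]
A given $(q,\lambda)$ comes from $O(R^2/|q|)$ pairs $(y,y')$. Indeed, this bounds the number of choices for $(y_1,y_1')$. Writing $y'=\lambda y+qv$, the equation $y_1v_2-y_2v_1=1$ then fixes $y_2$ modulo $y_1$.

For $t,t'\in[P,2P]$ define $\cE(q,\lambda)$ by
\[\sum_{\substack{P<p\le t,\ P<p'\le t'\\p'\equiv\lambda p\ (q),\ p\nmid q}}\log p\log p'=\rho^2\frac{\mathfrak s(q,\lambda)}{\varphi(|q|)}(t-P)(t'-P)+\cE(q,\lambda),\qquad\mathfrak s(q,\lambda)=\sum_{\substack{\chi\in\cX\\\operatorname{cond}\chi\mid q}}\chi(\lambda),\]
where $p,p'\in\cP_M$. We have
\[\sum_{0<|q|\ll P}\ \sum_\lambda|\cE(q,\lambda)|^2\ll P^4L^{-100}.\]
To see this, use orthogonality and pass to primitive characters, at a cost $O(P^3L^2)$. For a large constant $C$, conductors up to $L^C$ are covered by \eqref{SW}. Conductors of size $q_0>L^C$ contribute $\ll q_0^{-1}(q_0^2+P^2)P^2L^3$, by the multiplicative large sieve applied to the product of the two sums over primes.

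The primes dividing $q$ add $O(L^2)$ to $\cK$, which is negligible. Partial summation in $p$ and $p'$ costs a factor $O(L^{20})$. Hence, with a total error $\ll L^{30}R^2P^{-1}(P^2\cdot P^4L^{-100})^{1/2}$ in \eqref{disp}, we may replace $\cK$ by
\[P\,\mathfrak s(q,\lambda)\frac{|q|}{\varphi(|q|)}\cJ\Big(\frac{y_1}R,\frac{y_1'}R,\frac qP\Big),\qquad\cJ(u,u',v)=\frac{\rho^2}{|v|}\int_1^2\!\!\int_1^2\psi\Big(\frac{t'u-tu'}v\Big)\frac{dt\,dt'}{tt'}.\]
For $u,u'\asymp1$ the function $\cJ$ is bounded, vanishes for large $|v|$, and is continuous where $v\ne0$.

Let $\eta>0$. Cut off $\cJ$ continuously near $|v|=\eta$, removing smaller $|v|$, and truncate the identity $|q|/\varphi(|q|)=\sum_{m\mid q}\mu^2(m)/\varphi(m)$ at $m\le1/\eta$. By Lemma \ref{Geom} this costs $O(\eta R^2P^2)$. The arithmetic factor now depends only on $y,y'$ modulo some multiple $M'$ of $M$, determined by $\eta$. For fixed $y$, the analytic factor is a uniformly continuous function of $|y'|/R$ and $(\theta(y')-\theta(y))R^2/P$.

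Split $y'$ into classes modulo $M'$, split $|y'|/R$ into $O_\eta(1)$ short intervals, and take $H=\eta'P$ with $\eta'$ small in terms of $\eta$. On each piece, the weight divided by $P$ is within $\eta$ of
\[\frac{R^2}H\int\cJ_y(\vartheta)\,\one_{\vartheta\le\theta(y')\le\vartheta+H/R^2}\,d\vartheta,\]
for some $\cJ_y\ll_\eta1$ supported within $O(P/R^2)$ of $\theta(y)$. Summing over $y'$ produces the function $Z$ of Lemma \ref{Short} for the modulus $M'$, except for a set of $\vartheta$ of measure $O(H/R^2)$ at the edges of $\cA'$. Each $\vartheta$ occurs for $O(P)$ values of $y$. The left side of \eqref{disp} is therefore
\[\ll R^2P^2\Big(\eta+o(1)+O_\eta\Big(\max\int|Z(\vartheta)|\,d\vartheta\Big)\Big),\]
with the maximum taken over the pieces. Lemma \ref{Short} finishes the proof.
\end{proof}

\subsection{Removing a Divisibility Condition}

\begin{lemma}\label{Sparse}
Fix a sector $\cA$, and let $0<\eta<1$. Let $\cP$ be a finite set of primes for which $\cL=\sum_{p\in\cP}1/p$ is large in terms of $\eta$, and let $\Lambda_p\subset\Z^2$ be a sublattice of index $p$ for each $p\in\cP$. For all sufficiently large $R$ and all $\alpha,\beta:\cA_R\to[-1,1]$,
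\[\sum_{p\in\cP}\ \sum_{\det(x,y)=p}\alpha(x)\beta(y)\Big(\one_{x\in\Lambda_p}-\frac1{p+1}\Big)\ll_{\cA}\eta\cL R^2.\]
\end{lemma}
\begin{proof}
Let $H$ be large in terms of $\cP$ and $\eta$, and put $V=R/H$. The primitive vectors $s$ with $0<s_1\le V$ cut $\cA$ into $O(V^2)$ Farey cones. Each cone is spanned by the columns of a matrix $\gamma=(s,s')\in\SL_2(\Z)$ with $s_1+s_1'>V$. By Lemma \ref{Geom}, the terms in which $x,y$ are not interior to a common cone contribute $O(V^2|\cP|)$. The cones with $\min(s_1,s_1')<\eta V$ have total angle $O(\eta)$, so they contribute $O(\eta\cL R^2+V^2|\cP|)$. Both bounds are acceptable.

In any other cone write $x=\gamma u$ and $y=\gamma v$. Then $u,v$ lie in the set $\cU$ of primitive vectors with positive entries and $H/C\le u_1+u_2\le CH/\eta$, where $C=C(\cA)$. The cone contributes, in absolute value, at most
\[\Psi=\max_{\alpha,\beta:\,\cU\to\{\pm1\}}\ \sum_{p\in\cP}\ \sum_{\det(u,v)=p}\alpha(u)\beta(v)\Big(\one_{u\in\gamma^{-1}\Lambda_p}-\frac1{p+1}\Big).\]
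Apply Lemma \ref{Count} with modulus $\prod_{p\in\cP}p$. For large $R$, the total over these cones is $\ll_\eta V^2\,\bE\Psi$, where the $\gamma^{-1}\Lambda_p$ are now independent and uniformly distributed among the sublattices of index $p$. It suffices to prove that $\bE\Psi\ll_\eta H^2\cL^{2/3}$.

From now on constants may depend on $\eta$. Lemma \ref{Geom} holds for $\cU$ with $H$ in place of $R$. Put $K=\cL^{1/3}$. For $i\ge0$, divide $\cU$ into \emph{blocks of level $i$} according to the integer part of
\[\frac{H^2}{2^iK}\cdot\frac{u_1}{u_1+u_2}.\]
These partitions are nested. Give $p\in\cP$ level $i$ if $2^{i-1}<p\le2^i$, let $n_i$ be the number of such primes, and stop at the largest level that occurs. There are $O(H^2/(2^iK))$ blocks of level $i$. For each $p$, discard the pairs $u,v$ lying in different blocks of its level. This changes $\Psi$ by $O(H^2\cL/K)$.

For fixed $\alpha,\beta$, the contribution $W_{p,\mathfrak b}$ of $p$ to a block $\mathfrak b$ of its level has mean zero and size $O(K)$. Define
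\[\Xi_{\mathfrak b}=\sum_{\alpha,\beta:\,\mathfrak b\to\{\pm1\}}\exp\Big(\lambda\sum_{\mathfrak b'\subseteq\mathfrak b}\sum_pW_{p,\mathfrak b'}\Big),\qquad\lambda=(K\cL)^{-1/2},\]
where $\mathfrak b'$ runs over $\mathfrak b$ and its sub-blocks of all lower levels. At level $0$ we have $\Xi_{\mathfrak b}=4^{|\mathfrak b|}$. Let $\mathfrak b$ have level $i\ge1$, with halves $\mathfrak b_1,\mathfrak b_2$. Condition on the sublattices of lower level. By Hoeffding's lemma, the conditional mean of $\Xi_{\mathfrak b}$ is at most $\exp(O(\lambda^2K^2n_i))\,\Xi_{\mathfrak b_1}\Xi_{\mathfrak b_2}$. Jensen's inequality then gives
\[\bE\log\Xi_{\mathfrak b}\le\bE\log\Xi_{\mathfrak b_1}+\bE\log\Xi_{\mathfrak b_2}+O(\lambda^2K^2n_i).\]
Iterating, we find that the sum of $\bE\log\Xi_{\mathfrak b}$ over the blocks of top level is $\ll H^2(1+\lambda^2K\cL)\ll H^2$. On each such block, the maximum over $\alpha,\beta$ is at most $\lambda^{-1}\log\Xi_{\mathfrak b}$. Thus $\bE\Psi\ll H^2(\lambda^{-1}+\cL/K)\ll H^2\cL^{2/3}$.
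\end{proof}

\begin{proof}[Proof of Proposition \ref{TwoPoint}]
By Lemma \ref{Count} we have $S(R)\ll1$, and we may assume that $\cD$ is a rectangle with sides parallel to the axes. Let $p\in\cP_M$ be bounded. Multiplication by $\pi_p$ preserves $h$ and classes modulo $M$. It takes the pairs counted by $S(R/\sqrt p)$ to pairs in $\pi_p\cO$ of determinant $p$, with $(|x|,|y|)\in R\cD$. All but $O(R^2/p^2)$ of the images consist of primitive vectors, since $\pi_px$ is imprimitive only if $\bar\pi_p\mid x$. Conversely, if $x\in\pi_p\cO$ is primitive and $\det(x,y)=p$, then $y\in\Z x+p\cO\subset\pi_p\cO$. Hence
\[\frac{S(R/\sqrt p)}p=\frac1{R^2}\sideset{}{^*}\sum_{\det(x,y)=p}\big(h(x)(h(y)-\delta)+(h(x)-\delta)\delta\big)\one_{x\in\pi_p\cO}+O(p^{-2}),\]
where the other conditions on $x,y$ are those in $S(R)$. Cutting the range $0\le\theta(x)<\Theta$ into short intervals, we obtain $O(1)$ bilinear sums, each inside one sector.

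Given $\eta>0$, sum over $p\in\cP=\cP_M\cap(P_0,2^mP_0]$, with $P_0$ and then $m$ chosen large. Lemma \ref{Sparse} lets us replace the indicator by $1/(p+1)$, and so by $1/p$. Lemma \ref{Det} then applies to each dyadic range. For large $Y$ we conclude that
\[\sum_{p\in\cP}\frac{S(R/\sqrt p)}p\ll\eta\sum_{p\in\cP}\frac1p.\]
Now integrate against $dR/R$. Replacing $R/\sqrt p$ by $R$ changes each integral by $O(\log p)$. The integral in the proposition is therefore $O(\eta\log\omega)+O_\eta(1)$.
\end{proof}

\section{Selmer Ranks for a Random Set of Primes}

Assume from now on that $E(\Q)[2]=0$. Let $F$ be the cubic field generated by a point of order $2$, and put $K=k(E[2])$. The group $\operatorname{Gal}(K/\Q)$ has order at most $12$. It has a normal subgroup of order $3$, which fixes $k$ and fixes no nonzero point of $E[2]$. Consequently $H^1(K/\Q,E[2])=0$, and the silent primes that split in $k$ have density at least $1/6$.

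In the setting of Section \ref{sec-sel}, let $\varpi(\cS)$ be the proportion of $\sigma\in\{\pm1\}^\cS$ with $\dim\Sel(\cS,\sigma)\le1$.

\begin{proposition}\label{Random}
Let $\cS$ contain each prime $\ell\in(z_0,z]$ that splits in $k$ with probability $4/\ell$, independently. For every fixed integer $m\ge1$,
\[\limsup_{z\to\infty}\ \bP\big(\varpi(\cS)<2^{-m-1}\big)\le4\Big(\frac{17}{20}\Big)^m.\]
\end{proposition}
\begin{proof}
Silent primes may be ignored. For $t=1,2$, give the primes of width $t$ under consideration the weights $-\log(1-4/\ell)$, and let $\mu_t$ be the resulting probability measure. We can generate $\cS$ by making a Poisson number of independent draws from each $\mu_t$, ignoring repetitions. The mean number of draws is $\asymp\log\log z$. It may happen that there are no primes of width $1$, in which case we omit $\mu_1$.

\emph{Step 1: a Chebotarev property.} Consider the quadratic Hecke characters $\chi$ of $Fk$ and of $K$, and let $q_\chi$ be the norm of the conductor. By the zero-density estimate for Hecke characters of a fixed field \cite{Hu,HT}, there is $\eta>0$ such that only $O(q^{1/100})$ characters with $q_\chi\le q$ have a zero in
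\[\operatorname{Re}s\ge1-\eta,\qquad|\operatorname{Im}s|\le q_\chi.\]
Call $\chi$ \emph{exceptional} if it has such a zero and $q_\chi>(\log z)^4$. Call $\cS$ \emph{regular} if $|\cS|\le(\log\log z)^2$ and no exceptional character is unramified outside $\Sigma\cup\cS$. Subsets of regular sets are regular. Let $n$ be the product of the rational primes outside $\Sigma$ above which $\chi$ ramifies. Then $q_\chi\ll n^{12}$, and $\cS$ contains all these primes with probability at most $\prod_{\ell\mid n}4/\ell\ll n^{-1/2}\ll q_\chi^{-1/24}$. Summing over exceptional $\chi$, we see that $\cS$ is regular with probability $1-o(1)$.

We claim that if $\cS$ is regular, and $0\ne\xi\in H^1(\Q,E[2])$ is unramified outside $\Sigma\cup\cS$, then uniformly
\begin{equation}\label{Cheb}
\mu_t\{\ell\notin\cS:\ \xi\text{ is trivial at }\ell\}=2^{-t}+o(1).
\end{equation}
Represent $\xi$ by an element of $F^\times$ of square norm. It is not a square in $K$, because $H^1(K/\Q,E[2])=0$. For $\ell\notin\Sigma\cup\cS$ of width $t$, the indicator that $\xi$ is trivial at $\ell$ equals
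\[2^{-t}\Big(1+\sum_{\fl\mid\ell,\ \deg\fl=1}\Big(\frac\xi\fl\Big)\Big),\]
where $\fl$ runs over primes of $F$. Summing over primes of $K$ picks out width $2$, and summing over primes of $Fk$ picks out widths $1$ and $2$ together. Since $\mu_t(\cS)=o(1)$, it suffices to prove
\[\sum_{\N\fl\le z}\frac{\chi(\fl)}{\N\fl}=o(\log\log z)\]
for the nontrivial characters $\chi$ of $Fk$ and $K$ defined by $\sqrt\xi$. For this we show that $\sum_{\N\fl\le x}\chi(\fl)\log\N\fl=o(x)$ when $\exp((\log z)^\kappa)\le x\le z$, for any fixed $\kappa>0$. If $q_\chi\le(\log z)^4$, this is the Siegel--Walfisz theorem \cite{Mi}. Otherwise $\chi$ has no zero in the region above, and $\log q_\chi\ll\log z\,(\log\log z)^2$. The explicit formula truncated at height $(\log z)^4$ then gives the bound. This proves \eqref{Cheb}.

\emph{Step 2: random signs.} Make the draws of width $1$ first, and then those of width $2$. With probability $1-o(1)$ there are more than $m+\log\log\log z$ of the latter, and we condition on the numbers of draws. Give independent uniform signs to the new primes in all but the last $m$ draws.

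At a given step, let $Z$ be the order of the current Selmer group, and let $Z_0$ be the order of the kernel of its restriction to the new prime. By Lemma \ref{Step}, the new order $Z'$, averaged over the sign, equals
\[3Z_0-Z\quad\text{in width }1,\qquad\qquad3Z_0-Z/2\quad\text{in width }2.\]
If the current set is regular, \eqref{Cheb} shows that $Z_0$ has mean at most $1+(2^{-t}+o(1))Z$. A repetition has probability $o(1)$. In both widths we obtain
\[\bE Z'\le\tfrac35Z+3.\]
The initial order does not depend on $z$. Hence, just before the last $m$ draws, we have $\bE(Z\one_{\rm regular})\le8$ for large $z$.

\emph{Step 3: chosen signs.} In each of the last $m$ draws, choose a sign for which the dimension does not increase, as Lemma \ref{Step} allows. Suppose that the current set is regular and that $Z\ge4$. Apply \eqref{Cheb} to the three nonzero elements of a plane in the Selmer group. With probability at least $1/5$, the prime drawn is new and none of the three is trivial there. In that case $Z'=Z/4$. So each step multiplies $\bE(Z\one_{Z\ge4}\one_{\rm regular})$ by at most $1-\frac15\cdot\frac34=\frac{17}{20}$.

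The final dimension therefore exceeds $1$ with probability at most $2(17/20)^m+o(1)$. By Markov's inequality, outside a set of draws of probability $4(17/20)^m+o(1)$, at least half of the choices of signs in Step 2 extend to a choice giving dimension at most $1$. For these draws $\varpi(\cS)\ge2^{-m-1}$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

Replacing $(E,Q)$ by $(E^{-1},-Q)$ if necessary, we assume $a>0$. After translating the variable, we may also assume that $Q(0)>0$ and $w(E^{Q(0)})=(-1)^r$. The root number of $E^d$ depends only on the square classes of $d$ at $\infty$ and at the primes dividing $2N_E$. So there is a positive multiple $W$ of $2aDN_E$ such that
\begin{equation}\label{root}
w(E^{Q(n)})=(-1)^r\qquad\text{for all large }n\text{ with }W\mid2an.
\end{equation}
Let $\epsilon>0$ be a small absolute constant, to be chosen at the end, and put $s=\lceil\epsilon^{-50}\rceil$.

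\subsection{A Bipartite Graph of Twists}
There are positive integers $a_1,\dots,a_s,b_1,\dots,b_s$, with $W\mid a_i$, such that the $s^2$ differences $p_{ij}=b_j-a_i$ are distinct primes in $\cP_W$. Indeed, join a multiple $a'\le T$ of $W$ to an integer $b'\le2T$ when $b'-a'\in\cP_W$. This graph has density $\gg1/\log T$. By H\"older's inequality, $\gg T^{2s}(\log T)^{-s^2}$ tuples have all their differences in $\cP_W$, while only $O(T^{2s-1})$ tuples have two equal differences.

Our \emph{vertices} are the vectors $u_i=(1,a_i)$ and $v_j=(1,b_j)$, and our \emph{edges} are the pairs $(i,j)$. Note that $\det(u_i,v_j)=p_{ij}$ and $b_j\equiv1\pmod W$. Let $\pi_{ij}\equiv1\pmod W$ be the chosen element of norm $p_{ij}$. Since $\SL_2(\Z)$ surjects onto $\SL_2(\Z/m\Z)$ for every $m$, there is $\gamma_0\in\SL_2(\Z)$ with
\[\gamma_0\equiv\begin{pmatrix}1&b-1\\0&1\end{pmatrix}\pmod W,\qquad\gamma_0u_i\in\pi_{ij}\cO\quad\text{for all }i,j.\]
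Take $z_0\ge\max(s,W)$ larger than $|\det(u,v)|$ for any two vertices $u,v$. Let $M_0$ be a power of $\prod_{\ell\le z_0}\ell$ which is divisible by $W$, and so large that $\gamma\equiv\gamma_0\pmod{M_0}$ fixes the square class of $\N(\gamma u)$ in $\Q_\ell$, for every vertex $u$ and every $\ell\le z_0$. Put $M=M_0^2$, and let $U,\Theta$ correspond to $M$.

Let $\Gamma_R$ be the set of unimodular pairs $\gamma\equiv\gamma_0\pmod{M_0}$ whose columns have sizes in $[R,2R]$, and whose first column has angle in $[0,\Theta)$. By Lemma \ref{Count}, $|\Gamma_R|$ is asymptotic to a positive multiple of $R^2$. For $\gamma\in\Gamma_R$ and any edge, the vectors
\begin{equation}\label{edge}
x=\gamma u_i/\pi_{ij},\qquad y=\gamma v_j/\pi_{ij}
\end{equation}
form a unimodular pair with $x\equiv1$ and $y\equiv b+\sqrt D\pmod W$. Thus $B(x,y)=2an+b$ for a positive integer $n=n_{ij}\asymp R^2$ with $W\mid2an$. By \eqref{norm},
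\[4aQ(n_{ij})=\N x\cdot\N y,\qquad\text{so}\qquad Q(n_{ij})\in d_{ij}\Q^{\times2},\quad\text{where }d_{ij}=a\,\N(\gamma u_i)\,\N(\gamma v_j).\]
From now on $\gamma$ is a uniformly random element of $\Gamma_R$.

\subsection{The Large Primes}
Let $\cQ$ consist of the ideals above the silent primes in $(Y^{1-2\epsilon},Y^{1-\epsilon}]$ that split in $k$. Then $\delta\ge\epsilon/4$ for large $Y$. Put $h_{ij}=h(\gamma u_i)h(\gamma v_j)$, which equals $h(x)h(y)$ for the pair \eqref{edge}.

The requirement that $\pi_{ij}(x,y)(u_i,v_j)^{-1}$ be integral and congruent to $\gamma_0$ modulo $M_0$ is a condition on $(x,y)$ modulo $M$. Also, the columns of $\gamma$ are nearly parallel, so $(|x|,|y|)$ is an invertible linear function of their sizes, up to $o(1)$. Hence, with $o(R^2)$ exceptions, \eqref{edge} identifies $\Gamma_R$ with the unimodular pairs modulo $U$ which lie in certain classes modulo $M$ and have $(|x|,|y|)/R$ in a fixed parallelogram. We apply Proposition \ref{TwoPoint} to each class and each edge, and add the results. There is thus a constant $\omega$ such that, for every large $Y$, some $R\in[\sqrt Y/\omega,\sqrt Y]$ satisfies
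\begin{equation}\label{large}
\frac1{s^2}\sum_{i,j}\bE h_{ij}\ge\tfrac34\delta^2.
\end{equation}
We fix such an $R$.

\subsection{The Small Primes}
Put $z=Y^{3\epsilon}$. The square classes of $d_{ij}$ at the places of $\Sigma$ do not depend on $\gamma$. We use them to define $\Sel(\cdot,\cdot)$ and $\varpi(\cdot)$ for the edge $(i,j)$. Let $\cS_{ij}$ be the set of primes in $(z_0,z]$ dividing $d_{ij}$ to an odd power, and let $\sigma_{ij}$ record the square classes of $d_{ij}$ at these primes. Put
\[g_{ij}=\one_{\dim\Sel(\cS_{ij},\sigma_{ij})\le1},\qquad\varpi_{ij}=\varpi(\cS_{ij}),\qquad\Phi_{ij}=g_{ij}-\varpi_{ij}.\]
If $h_{ij}=1$, every prime factor of $d_{ij}$ above $z$ is silent. In view of \eqref{parity} and \eqref{root},
\begin{equation}\label{goal}
h_{ij}g_{ij}=1\quad\Longrightarrow\quad\dim\Sel_2(E^{Q(n_{ij})})=r.
\end{equation}

Consider a $4$-cycle, with vertices $u_i,u_{i'},v_j,v_{j'}$, where $i\ne i'$ and $j\ne j'$. We compare it with the following \emph{model}. Independently for each $\ell\in(z_0,z]$ split in $k$, attach $\ell$ to at most one of the four vertices, each with probability $2/\ell$. Put $\ell$ into the sets of the two edges at that vertex, with two independent uniform signs.

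\begin{lemma}\label{Model}
For large $Y$, the joint law of the four pairs $(\cS,\sigma)$ on a $4$-cycle is within $O(\epsilon^{50})$ of the model in total variation. The implied constant is absolute.
\end{lemma}
\begin{proof}
We assign a \emph{type} to each $\ell\in(z_0,z]$, depending only on $\gamma$ modulo $\ell^2$. The type is $0$ if $\ell$ divides none of the four norms $\N(\gamma u)$, and \emph{degenerate} if $\ell^2$ divides their product. Otherwise the type records the vertex whose norm is divisible by $\ell$, and the signs on its two edges. There are $16$ types of this last kind. Inert primes always have type $0$.

Suppose first that $\gamma$ is uniform in $\SL_2(\Z/\ell^2\Z)$, with $\ell$ split. Then $\N(\gamma u)=\lambda_1(u)\lambda_2(u)$, where $(\lambda_1,\lambda_2)$ is a uniform pair of linear forms with a given unit determinant. No two vertices are proportional modulo $\ell$, so the degenerate type has probability $O(\ell^{-2})$. Condition on $\ell\mid\lambda_1(u)$, an event of probability $1/(\ell+1)$, and let $v,v'$ be the neighbours of $u$. Then $\lambda_1(u)/\ell$ is uniform modulo $\ell$ and independent of $\gamma$ modulo $\ell$, and its Legendre symbol is a common factor of the two signs. If we replace $\lambda_2$ by $\lambda_2+t\lambda_1$, the product of the two signs becomes
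\[\Big(\frac{(t+t_1)(t+t_2)}\ell\Big),\qquad t_1=\frac{\lambda_2(v)}{\lambda_1(v)}\ne t_2=\frac{\lambda_2(v')}{\lambda_1(v')}.\]
The sum of this symbol over $t$ modulo $\ell$ is $-1$. The case $\ell\mid\lambda_2(u)$ is symmetric. So each of the $16$ types has probability $1/(2\ell)+O(\ell^{-2})$. The product of these local laws is therefore within $O(1/z_0)$ of the model.

It remains to compare $\Gamma_R$ with the product law. By Lemma \ref{Count} there is an absolute $\kappa_1>0$ with the following property: if $m\le Y^{2\kappa_1}$ is coprime to $M$, every event defined modulo $m^2$ has its expected probability up to $O(Y^{-4\kappa_1})$. Prescribe all the types, and suppose that the product $m$ of the primes of nonzero type is at most $Y^{\kappa_1}$. Requiring type $0$ at the other primes is a sieve problem of dimension at most $8$. By the fundamental lemma \cite[Lemma 6.3]{IK} with level $Y^{\kappa_1}$, the probability of this pattern is its probability under the product law times $1+O(e^{-\kappa_1/(3\epsilon)})$, plus an error $O(Y^{-3\kappa_1})$. There are $O(Y^{2\kappa_1})$ such patterns. Under the product law,
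\[\bP(m>Y^{\kappa_1})\le e^{-\kappa_1/(3\epsilon)}\,\bE\,m^{1/\log z}\ll e^{-\kappa_1/(3\epsilon)}.\]
The total distance is thus $O(1/z_0+e^{-\kappa_1/(3\epsilon)})+o(1)$, with an absolute constant.
\end{proof}

In the model, the signs on different edges are independent once the sets are given. So the product of the four functions $\Phi$ has mean zero there. Recall that $h_{ij}$ is a function of $i$ times a function of $j$. Two applications of Cauchy--Schwarz, followed by Lemma \ref{Model}, give
\begin{equation}\label{box}
\bE\Big|\frac1{s^2}\sum_{i,j}h_{ij}\Phi_{ij}\Big|^4\le\frac1{s^4}\sum_{i,i',j,j'}\bE\,\Phi_{ij}\Phi_{ij'}\Phi_{i'j}\Phi_{i'j'}\ll\epsilon^{50}+\frac1s\ll\epsilon^{50}.
\end{equation}

Let $m$ be the least integer with $5(17/20)^m\le\epsilon^2/64$, so that $2^{-m}\gg\epsilon^9$. In the model, each $\cS_{ij}$ has the law considered in Proposition \ref{Random}. Hence $\bP(\varpi_{ij}<2^{-m-1})\le\delta^2/4+O(\epsilon^{50})$ for large $Y$. Combining this with \eqref{large} and \eqref{box}, we obtain
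\[\frac1{s^2}\sum_{i,j}\bE\,h_{ij}g_{ij}\ \ge\ 2^{-m-1}\Big(\frac{\delta^2}2-O(\epsilon^{50})\Big)-O(\epsilon^{25/2}).\]
All constants here are absolute, and the main term is $\gg\epsilon^{11}$. We fix $\epsilon$ so small that the right side is $\gg\epsilon^{11}$.

\subsection{Counting the Twists}
By \eqref{goal}, there is an edge for which $\gg R^2\gg Y$ elements $\gamma\in\Gamma_R$ give an integer $n=n_{ij}\ll Y$ with $\dim\Sel_2(E^{Q(n)})=r$. Take $Y$ to be a small constant times $X$, so that all these $n$ belong to the set $\mathcal N$ counted in Theorem \ref{Main}.

For the pair \eqref{edge}, the values $n$ and $\N x$ determine $\N y$ and $B(x,y)$. They therefore determine $(x,y)$ up to a unit of norm $1$, and $\gamma$ up to $O(1)$ choices. Moreover $\N x\equiv1\pmod W$, so $\N x$ is a divisor of $Q(n)$ of size $\asymp R^2$. Each $n$ thus occurs $O(\Delta(Q(n)))$ times. For $t>1$, H\"older's inequality and Lemma \ref{Ten} give
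\[X\ll\sum_{n\in\mathcal N}\Delta(|Q(n)|)\le|\mathcal N|^{1-1/t}\Big(X(\log X)^{2^t-t-1+o(1)}\Big)^{1/t}.\]
Since $(2^t-t-1)/(t-1)\to\log4-1$ as $t\to1$, the theorem follows.\qed

\begin{proof}[Proof of Corollaries \ref{CorFib} and \ref{CorAn}]
If $4N_E\mid n$, then $w(E^{n^2+1})=w(E)$. Suppose next that an odd prime $\ell$ divides $N_E$ to an odd power. Since $\sum_{n\bmod\ell}(\frac{n^2+1}\ell)=-1$, there are infinitely many $n$, divisible by $4$ and by the other primes of $N_E$, for which $n^2+1$ is a nonresidue modulo $\ell$. For these, $w(E^{n^2+1})=-w(E)$. So Theorem \ref{Main} applies with $r=0$ in both cases of Corollary \ref{CorFib}.

If $\dim\Sel_2(E^d)=r\le1$ and $E(\Q)[2]=0$, the Cassels--Tate pairing shows that the $2^\infty$-Selmer corank of $E^d$ is $r$. This gives Corollary \ref{CorAn}.
\end{proof}

\end{document}
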